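\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmn}{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\newcommand{\GL}{\mathit{GL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fA}{\mathfrak{A}}

\begin{document}
\title{Wild lifting of simple characters}
\author{Claude}
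\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We lift the simple character of a supercuspidal representation of $\GL_n$ over a non-archimedean local field to an arbitrary finite Galois extension. We prove that the base change contains the lift at all levels above the last ramification break of the extension. This extends the tame lifting theorem of Bushnell and Henniart to wildly ramified extensions. We also prove a converse and a description of automorphic induction, each with an error proportional to the last break. There is no restriction on the rank, the depth or the characteristic.
\end{abstract}

\section*{Introduction}
Fix a non-archimedean local field $K$ of residue characteristic $p$. The supercuspidal representations of $\GL_n(K)$ are built from the simple characters of Bushnell and Kutzko \cite{BK}. By \cite{LRS} and \cite{HT}, they correspond to the irreducible $n$-dimensional representations of the Weil group $W_K$. The explicit form of this correspondence is still poorly understood when $p$ divides $n$.

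A representation of $W_K$ is analysed by restricting it to the Weil groups of finite extensions. One therefore wants to know what base change and automorphic induction do to a simple character. For tamely ramified extensions, Bushnell and Henniart answered this question in \cite{BHI} and \cite{BHIV}. In \cite{BHeff}, they used the answer to reduce the description of the correspondence, up to tame twists, to parameters which are irreducible on wild inertia. No tame extension simplifies such a parameter.

Beyond this point, the known results concern special classes. Prime degree is treated in \cite{Ku}, \cite{He} and \cite{Mo}, and there are recent local constructions in ranks three and four in \cite{G3} and \cite{G4}. Imai and Tsushima \cite{IT}, building on \cite{BHepi}, determine the parameters of Swan conductor one. For representations of Carayol type, the restriction of the parameter to certain ramification subgroups is described in \cite{BHCar}. The proof in \cite{IT} reaches a character through a tame extension followed by a wild one, and the wild step is taken only on the Galois side.

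This paper treats the wild step on the automorphic side, for all supercuspidal representations. Our aims are
\begin{itemize}
\item to define the lift of a simple character to any finite extension, and
\item to compare this lift with base change and automorphic induction.
\end{itemize}

Let $\pi$ be a supercuspidal representation of $\GL_n(K)$ with parameter $\sigma$. Let $\theta$ be a simple character in $\pi$, attached to a simple stratum $[\fA,m,0,\beta]$. There is a natural additive norm $\omega$ on $M_n(K)$ such that the domain of $\theta$ is defined by $\omega(h-1)>0$. Let $L$ be a finite extension of $K$, and put
\[
 H_{L,t}=\{h\in \GL_n(L)\mid \omega(h-1)>t\}\qquad (t\ge 0).
\]
In an orthogonal basis of $L$ over $K$, an element $h\in H_{L,0}$ becomes a square matrix of size $[L:K]$ with entries in $M_n(K)$. We define $\theta_L(h)$ to be the product of the values of $\theta$ on the pivots of this matrix. This turns out to be a character of $H_{L,0}$.

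Write $I_K^x$ for the ramification subgroups in the upper numbering. Let $b(L/K)$ be the last upper break of $L/K$, and let $w(L/K)$ be the valuation of its logarithmic different. We have $0\le w(L/K)\le b(L/K)$, and both vanish exactly for tame extensions.

\begin{thmn}
Let $L/K$ be a finite Galois extension. Put $b=b(L/K)$ and $w=w(L/K)$.
\begin{enumerate}
\item The base change of $\pi$ to $L$ contains the character $\theta_L$ of $H_{L,b-w}$.
\item Let $\sigma'$ be the parameter of any irreducible representation of $\GL_n(L)$ containing this character. If $x>7n^5b$, then every irreducible constituent of $\sigma'|_{I_K^x}$ occurs in $\sigma$.
\item Let $F$ be a subfield of $K[\beta]$ which is separable over $K$. Let $\sigma'$ be the parameter of an irreducible representation of the centralizer $\GL_{n/[F:K]}(F)$ which contains the restriction of $\theta$. Then $\sigma$ and $\Ind_{F/K}\sigma'$ are isomorphic on $I_K^x$ for $x>19n^5b(F/K)$.
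\end{enumerate}
\end{thmn}

For tame extensions the error terms vanish, and the statements are due to Bushnell and Henniart. In general the errors do not depend on $K$ or on the depth of $\pi$. If $K[\beta]$ is separable, then the case $F=K[\beta]$ gives $\sigma$ explicitly on the higher ramification subgroups (Corollary \ref{cor:LLC}).

The theorem falls short of a complete explicit correspondence. It says nothing about the levels below the break, and so it does not recover the theorem of \cite{IT}. The trace identity behind assertion 1 fails below the break (Remark \ref{rem:sharp1}). An error proportional to the break is unavoidable in assertion 3 (Remark \ref{rem:sharp2}), but we have not tried to optimize the factor $n^5$.

Section \ref{sec:det} isolates the property of $\theta$ that we use, namely the relation $\theta(1+XY)=\theta(1+YX)$, and constructs the lift. The construction is a filtered form of the Dieudonn\'e determinant, and the relation is familiar from the description of $K_1$ of a ring (cf.\ \cite{Va}). Section \ref{sec:simple} checks the relation for simple characters. The precise statements are given in Section \ref{sec:main}.

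In Section \ref{sec:cyc}, we treat a cyclic extension of prime degree. We show that every element of $H_{L,b-w}$ is twisted conjugate to one of the form $1+aX$, with $X\in M_n(K)$ and a fixed $a\in L$ of trace one. On such elements, both the norm and $\theta_L$ can be computed in a commutative ring. This yields a fundamental lemma, which may be compared with that of Kottwitz \cite{Ko} for unramified extensions. Section \ref{sec:gal} passes to Galois extensions and to positive characteristic.

In Section \ref{sec:ad}, the Plancherel formula gives an upper bound for the adjoint Swan conductor of a representation containing one of our characters. By the conductor formula of \cite{BHK}, the bound is attained by $\pi$. Section \ref{sec:conv} deduces assertion 2 from this, and Section \ref{sec:AI} proves assertion 3. The use of Swan conductors of tensor products to compare parameters follows \cite{Hei} and \cite{BHram}.

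\subsection*{Notation}
Let $v$ be the valuation on an algebraic closure of $K$ with $v(K^\times)=\mathbb{Z}$. For a finite separable extension $F$ of $K$, we write
\begin{itemize}
\item $\cO_F$, $\fp_F$ and $q_F$ for its ring of integers, its maximal ideal and the order of its residue field,
\item $e_F$ for its ramification index over $K$,
\item $I_F^x$, for $x>0$, for the ramification subgroup of $W_F$ of upper index $e_Fx$,
\item $\sw(\rho)=\int_0^\infty \dim(\rho/\rho^{I_F^x})\,dx$ for a smooth representation $\rho$ of $W_F$ of finite dimension.
\end{itemize}
Thus $\sw(\rho)$ is the Swan conductor divided by $e_F$. It does not change under restriction to a tame extension. For a finite separable extension $L/F$ with different $\mathfrak{d}_{L/F}$, put
\[
 b(L/F)=\inf\{x>0\mid I_F^x\subset W_L\},\qquad
 w(L/F)=v(\mathfrak{d}_{L/F})-e_F^{-1}+e_L^{-1}.
\]
The number $w$ is additive in towers. By the theory of the Herbrand function (\cite[IV]{Se}, \cite[Appendice]{De}), we have
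\begin{equation}\label{herb}
 I_F^x=I_L^{x-w(L/F)}\qquad\text{for } x>b(L/F).
\end{equation}

Representations are smooth and complex. For an irreducible representation $\pi$ of $\GL_n(F)$, let $\sigma_\pi$ be the semisimple representation of $W_F$ underlying its Langlands parameter. The base change $\pi_L$ is the representation of $\GL_n(L)$ attached to the restriction of the Langlands parameter of $\pi$.

\section{Determinantal characters}\label{sec:det}
\subsection{Norms}
A norm on an $F$-vector space $M$ of finite dimension is a function $\nu\colon M\to\mathbb{R}\cup\{\infty\}$, finite away from $0$, such that $\nu(cx)=v(c)+\nu(x)$ and $\nu(x+y)\ge\min(\nu(x),\nu(y))$. Non-zero vectors $x_i$ are orthogonal if $\nu(\sum c_ix_i)=\min\nu(c_ix_i)$ for all scalars $c_i$.

Orthogonality means linear independence in the associated graded space, which has dimension $\dim M$ over the graded field of $F$. Hence orthogonal bases exist. Moreover, an orthogonal family of $k$ vectors can be enlarged by a vector from any subspace of dimension greater than $k$. Tensor products, spaces of homomorphisms and exterior powers inherit norms, for which the usual bases made from orthogonal bases are orthogonal.

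\begin{defn}
Let $A\simeq M_n(F)$. A determinantal pair on $A$ consists of
\begin{itemize}
\item a norm $\omega$ on $A$ with $\omega(1)=0$ and $\omega(XY)\ge\omega(X)+\omega(Y)$, and
\item a smooth character $\theta$ of the group $\{1+X\mid\omega(X)>0\}$ such that
\begin{equation}\label{rel}
 \theta(1+XY)=\theta(1+YX)\qquad\text{whenever }\omega(X)+\omega(Y)>0.
\end{equation}
\end{itemize}
\end{defn}

For $s\ge0$, put $\fh_s=\{X\in A\mid\omega(X)>s\}$ and $H_s=1+\fh_s$. The latter is a compact open subgroup of $A^\times$. Let $\Delta$ generate the top exterior power of $M_n(\cO_F)$, and put
\[
 \lambda(\omega)=-\omega(\Delta).
\]
This does not depend on the identification of $A$ with $M_n(F)$. It vanishes if $\omega$ is the operator norm of a norm on $F^n$.

\subsection{Construction of the lift}
Fix a determinantal pair $(\omega,\theta)$ on $A$. For normed spaces $M$ and $M'$, we again write $\omega$ for the norm on $A\otimes\Hom(M,M')$. Put
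\[
 H(M)=\{1+Z\mid Z\in A\otimes\End(M),\ \omega(Z)>0\}.
\]
An ordered orthogonal basis of $M$ turns the elements of $H(M)$ into matrices over $A$. By Gaussian elimination, each $h\in H(M)$ is uniquely a product $u^-\diag(h_1,\dots,h_k)u$. Here $h_i\in H_0$, and $u^-,u\in H(M)$ are lower and upper unipotent. We put
\[
 \theta_M(h)=\theta(h_1)\cdots\theta(h_k).
\]
Adding a constant to the norm of $M$ changes neither $H(M)$ nor $\theta_M$.

\begin{lem}\label{lem:det}
\begin{enumerate}
\item The function $\theta_M$ is a smooth character, independent of the basis.
\item For an orthogonal sum, $\theta_{M\oplus M'}$ is trivial on block unipotent elements, and sends $\diag(h,h')$ to $\theta_M(h)\theta_{M'}(h')$.
\item If $X\in A\otimes\Hom(M',M)$ and $Y\in A\otimes\Hom(M,M')$ satisfy $\omega(X)+\omega(Y)>0$, then
\begin{equation}\label{relM}
 \theta_M(1+XY)=\theta_{M'}(1+YX).
\end{equation}
\end{enumerate}
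\end{lem}
\begin{proof}
Fix bases of $M$ and $M'$, and concatenate them. By the definition,
\[
 \theta_{M\oplus M'}\bigl(u^-\diag(h,h')u\bigr)=\theta_M(h)\theta_{M'}(h')
\]
for block unipotent $u^-$ and $u$. If $X$ and $Y$ have positive norm, then the block diagonal factor of
\begin{equation}\label{swap}
 \begin{pmatrix}1&X\\0&1\end{pmatrix}\begin{pmatrix}1&0\\Y&1\end{pmatrix}
 \quad\text{is}\quad \diag\bigl(1+XY,(1+YX)^{-1}\bigr).
\end{equation}
Suppose that $\theta_M$ and $\theta_{M'}$ are characters. It follows that $\theta_{M\oplus M'}$ is a character if and only if \eqref{relM} holds for all $X$ and $Y$ of positive norm.

We prove the latter condition for $\dim M'=1$, by induction on $\dim M$. For $\dim M=1$ it follows from \eqref{rel}. In general, split the column $X$ into its first entry $X_1$ and the rest $X_2$, and split the row $Y$ in the same way. The first pivot of $1+XY$ is $1+X_1Y_1$, and the remaining block after elimination is $1+X_2(1+Y_1X_1)^{-1}Y_2$. By \eqref{rel} and induction,
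\[
 \theta_M(1+XY)=\theta(1+Y_1X_1)\,\theta\bigl(1+(1+Y_1X_1)^{-1}Y_2X_2\bigr)=\theta(1+YX).
\]

Hence every $\theta_M$ is a character, by induction on the dimension. The equivalence above now gives \eqref{relM} for all $M$ and $M'$, when $X$ and $Y$ have positive norm. Adding a constant to the norm of $M'$ gives assertion 3. If $M'$ is $M$ with another basis and $Y$ is the identity, then \eqref{relM} says that $\theta_M$ is independent of the basis. Smoothness holds because the pivots of $1+Z$ lie in $H_s$ when $\omega(Z)>s$.
\end{proof}

Let $L/F$ be a finite extension, with the norm $v$. Multiplication embeds $L$ isometrically in $\End_F(L)$. So $A_L=A\otimes_FL$ is a normed subalgebra of $A\otimes\End_F(L)$. We write $\fh_{L,s}$ and $H_{L,s}$ for the lattices and groups defined by $\omega$ in $A_L$.

\begin{defn}
The lift of $\theta$ to $L$ is the restriction to $H_{L,0}$ of the character $\theta_M$ for $M=L$. From now on, $\theta_L$ denotes this restriction.
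\end{defn}

\begin{lem}\label{lem:lift}
\begin{enumerate}
\item The pair $(\omega,\theta_L)$ is determinantal on $A_L$, and is invariant under $\Aut(L/F)$. The number $\lambda(\omega)$ is the same over $F$ and over $L$.
\item For a finite extension $L'/L$, we have $(\theta_L)_{L'}=\theta_{L'}$.
\item If $R\subset A$ is a commutative $F$-subalgebra and $h\in H_{L,0}\cap(R\otimes L)$, then $\theta_L(h)=\theta(\Nr_{R\otimes L/R}(h))$.
\end{enumerate}
\end{lem}
\begin{proof}
The relation \eqref{rel} for $\theta_L$ is a case of \eqref{relM}. So is the invariance, since an automorphism of $L$ acts by conjugation with an isometry. An orthogonal basis of $A$ remains one of $A_L$, which gives the claim on $\lambda$.

For assertion 2, choose an orthogonal basis of $L'$ over $L$. It decomposes the normed $F$-space $L'$ into an orthogonal sum of copies of $L$, with norms shifted by constants. The claim then follows from Lemma \ref{lem:det}.2.

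In assertion 3, the matrix of $h$ has entries in $R$. The product of its pivots is therefore its determinant over $R$, which is the norm.
\end{proof}

\subsection{Parabolic induction}
We record two standard facts. Let $\vartheta$ be a character of a compact open subgroup $H$ of $\GL_n(F)$.

\begin{lem}\label{lem:par}
\begin{enumerate}
\item Let $P$ be a parabolic subgroup, and let $\rho$ be an irreducible representation of its Levi quotient. Suppose that $H\cap P$ acts by $\vartheta$ on a non-zero vector of $\rho$. Then some irreducible subquotient of the parabolic induction of $\rho$ contains $\vartheta$.
\item Suppose that an irreducible representation $\pi$ contains $\vartheta$. Then there is a connected component of the tempered dual whose members $\pi_1$ all contain $\vartheta$, and have $\sigma_{\pi_1}\simeq\sigma_\pi$ on the inertia group.
\end{enumerate}
\end{lem}
\begin{proof}
For assertion 1, the given vector is the value at $1$ of a $\vartheta$-eigenfunction supported on $PH$. For assertion 2, write $\pi$ as a quotient of $\delta_1\chi_1\times\dots\times\delta_k\chi_k$, with $\delta_i$ square integrable and $\chi_i$ unramified. The restriction of this induced representation to a compact subgroup does not depend on the $\chi_i$. When the $\chi_i$ are unitary, it is irreducible and tempered.
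\end{proof}

\section{Simple characters}\label{sec:simple}
Let $V=K^n$ and $A=\End_K(V)$. Let $\pi$ be a supercuspidal representation of $A^\times$. It contains a maximal simple type, and hence a simple character $\theta$ of $H^1(\beta,\fA)$ for the underlying simple stratum $[\fA,m,0,\beta]$ (\cite[(8.4.1)]{BK}). In depth zero we take $\beta=0$, $\fA$ maximal and $\theta$ trivial. Put $E=K[\beta]$.

The lattice chain of $\fA$, of period $e$, defines a norm on $V$. Let $\nu$ be the operator norm on $A$, so that the $i$-th power of the radical of $\fA$ is $\{\nu\ge i/e\}$. Choose a defining sequence for the stratum (\cite[(2.4.2)]{BK}) and end it with $0$:
\[
 \beta=\gamma_0,\ \gamma_1,\ \dots,\ \gamma_g=0.
\]
Let $0=r_0<r_1<\dots<r_g=m/e$ be the corresponding jumps, divided by $e$. Thus $r_k=-k_0(\gamma_{k-1},\fA)/e$ for $0<k<g$. In depth zero we have $g=0$. Let $B_k$ be the centralizer of $\gamma_k$ in $A$. The dimensions of the $B_k$ do not decrease, and $B_g=A$. We define a norm on $A$ by
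\begin{equation}\label{omega}
 \omega(X)=\max\Bigl\{\min_k\bigl(\nu(X_k)-r_k/2\bigr)\Bigm| X=\sum_{k=0}^gX_k,\ X_k\in B_k\Bigr\}.
\end{equation}

\begin{prop}\label{prop:simple}
We have $H_0=H^1(\beta,\fA)$, and $(\omega,\theta)$ is a determinantal pair. Moreover, $\omega(cX)=v(c)+\omega(X)$ for $c\in E$ and $X\in A$.
\end{prop}
\begin{proof}
Let $M$ be a normed $K$-space whose norm takes rational values. The norm on $V\otimes M$ defines an $\cO_E$-lattice sequence $\Lambda$. We use the following facts from \cite[\S3.1]{BK} and \cite[\S5]{BK2} (see also \cite[\S2]{SS}).
\begin{itemize}
\item The element $\beta\otimes1$ gives a simple stratum on $\Lambda$, with defining sequence $\gamma_k\otimes1$ and the same normalized jumps.
\item The lattice
\[
 \fh^1(\beta,\Lambda)=\sum_k\{Z\in B_k\otimes\End(M)\mid\nu(Z)>r_k/2\}
\]
is closed under multiplication, and $H^1(\beta,\Lambda)=1+\fh^1(\beta,\Lambda)$.
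\item The transfer of $\theta$ is a character of $H^1(\beta,\Lambda)$. In an orthogonal basis of $M$, it is trivial on upper and lower unipotent elements and equals $\theta$ on each diagonal block.
\end{itemize}
The displayed lattice is $\{Z\in A\otimes\End(M)\mid\omega(Z)>0\}$. The case $\dim M=1$ gives the first claim. The case $\dim M=3$ shows that $\omega(X)>s$ and $\omega(Y)>s'$ imply $\omega(XY)>s+s'$, for all rational $s$ and $s'$. Hence $\omega(XY)\ge\omega(X)+\omega(Y)$.

Suppose that $\omega(X)+\omega(Y)>0$. We can choose $M$ of dimension two so that both factors in \eqref{swap} lie in $H^1(\beta,\Lambda)$. Evaluating the transfer on their product gives \eqref{rel}.

Finally, $\omega(c)\ge\nu(c)=v(c)$ for $c\in E^\times$. Applying this to $c$ and $c^{-1}$ gives the last claim. It also gives $\omega(1)\ge0$, while $\omega(1)\ge2\omega(1)$ gives $\omega(1)\le0$.
\end{proof}

\begin{rem}
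The proof shows that $\theta_L$ is the restriction to $H_{L,0}$ of the transfer of $\theta$ to $\Aut_K(V\otimes L)$. Restriction of the transfer is also how the tame lift is made in \cite{BHI}. On $E\otimes L$, the character $\theta_L$ is $\theta\circ\Nr_{E\otimes L/E}$. If $\nu(Z)>m/2e$, then
\[
 \theta_L(1+Z)=\psi\bigl(\Tr_{L/K}\tr(\beta Z)\bigr),
\]
where $\psi$ is the additive character used to define $\theta$.
\end{rem}

\begin{prop}\label{prop:BHK}
We have $2\lambda(\omega)\le\sw(\sigma_\pi\otimes\sigma_\pi^\vee)$.
\end{prop}
\begin{proof}
The conductor formula \cite[Theorem 6.5]{BHK}, with the recursion for the generalized discriminant in \cite[\S3]{BHram}, states that
\[
 \sw(\sigma_\pi\otimes\sigma_\pi^\vee)=\sum_{k=1}^g r_k(\dim_KB_k-\dim_KB_{k-1}).
\]
Choose a $\nu$-orthogonal basis $(X_i)$ of $A$ as follows: start with a basis of $B_0$, and for each $k\ge1$ add $\dim B_k-\dim B_{k-1}$ vectors from $B_k$. A vector taken from $B_k$ satisfies $\omega\ge\nu-r_k/2$. After rescaling one vector, the exterior product of the $X_i$ is $\Delta$. Then $\sum\nu(X_i)=-\lambda(\nu)=0$, and
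\[
 -\lambda(\omega)\ge\sum_i\omega(X_i)\ge-\frac12\sum_{k=1}^g r_k(\dim B_k-\dim B_{k-1}).\qedhere
\]
\end{proof}

\section{Base change and automorphic induction}\label{sec:main}
The first theorem holds for every determinantal pair.

\begin{thm}\label{thm:BC}
Let $(\omega,\theta)$ be a determinantal pair on $M_n(F)$. Let $L/F$ be a finite Galois extension, and let $s\ge b(L/F)$. If an irreducible essentially tempered representation $\pi$ of $\GL_n(F)$ contains $\theta|_{H_s}$, then $\pi_L$ contains the restriction of $\theta_L$ to $H_{L,s-w(L/F)}$.
\end{thm}

In the next two theorems, $\pi$, $\theta$, $E$ and $\omega$ are as in Section \ref{sec:simple}, and $\sigma=\sigma_\pi$.

\begin{thm}\label{thm:conv}
Let $L/K$ be a finite Galois extension. Put $b=b(L/K)$, and let $t\ge b-w(L/K)$. Let $\pi'$ be an irreducible representation of $\GL_n(L)$ containing $\theta_L|_{H_{L,t}}$. If
\[
 x>b+n^3(n^2+1)(b+2t),
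\]
then every irreducible constituent of $\sigma_{\pi'}|_{I_K^x}$ occurs in $\sigma$.
\end{thm}

\begin{thm}\label{thm:AI}
Let $F$ be a subfield of $E$ which is separable over $K$. Let $\pi'$ be an irreducible representation of $\Aut_F(V)$ containing the restriction of $\theta$ to $H_0\cap\Aut_F(V)$. Then
\[
 \sigma|_{I_K^x}\simeq(\Ind_{F/K}\sigma_{\pi'})|_{I_K^x}\qquad\text{for } x>19n^5\,b(F/K).
\]
\end{thm}

By Proposition \ref{prop:simple}, these give the theorem in the introduction: take $s=b$ in Theorem \ref{thm:BC}, and $t=b-w\le b$ in Theorem \ref{thm:conv}. We prove them in Sections \ref{sec:gal}, \ref{sec:conv} and \ref{sec:AI}.

\section{Cyclic extensions}\label{sec:cyc}
In this section, $L/F$ is cyclic of prime degree $\ell$, with generator $\tau$. Put $b=b(L/F)$, $w=w(L/F)$ and $c=b-w$. If $L/F$ is tame, all three vanish. Otherwise $\ell=p$, and the usual ramification break $j\ge1$ of $L/F$ satisfies
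\[
 c=j/e_L,\qquad w=(p-1)c,\qquad b=pc.
\]
In both cases $\ell w=(\ell-1)b$.

\subsection{Twisted conjugacy}
\begin{lem}\label{lem:a}
There are $a\in L$ with $\Tr_{L/F}(a)=1$ and an $F$-subspace $L_1\subset L$ of dimension $\ell-1$ such that
\begin{equation}\label{split}
 v\bigl(ax+(\tau-1)y\bigr)=\min\bigl(v(x)-w,\ v(y)+c\bigr)\qquad(x\in F,\ y\in L_1).
\end{equation}
In particular, $v(\Tr_{L/F}z)\ge v(z)+w$ for $z\in L$.
\end{lem}
\begin{proof}
If $L/F$ is unramified, take an integral $a$ of trace one. Let $L_1$ be spanned by lifts of a basis of a complement of the residue field of $F$ in that of $L$. Then \eqref{split} follows from the additive form of Hilbert's theorem 90 for the residue fields.

If $L/F$ is ramified, let $L_1$ be spanned by $\varpi_L^i$ for $1\le i<\ell$, where $\varpi_L$ is a uniformizer. In the tame case, choose $\varpi_L$ to be an eigenvector of $\tau$, and take $a=1/\ell$.

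In the wild case, \cite[V, \S3]{Se} gives $\Tr_{L/F}(\fp_L^i)=\fp_F^{[(i+d)/p]}$ with $d=(p-1)(j+1)$. So there is $a$ of trace one with $e_Lv(a)=-(p-1)j$. We also have $e_Lv((\tau-1)\varpi_L^i)=i+j$ for $1\le i<p$. These $p$ integers are distinct modulo $p$, which gives \eqref{split}.

By \eqref{split} and a dimension count, every $z\in L$ has the form $ax+(\tau-1)y$. Then $x=\Tr_{L/F}z$, and the last claim follows.
\end{proof}

Let $(\omega,\theta)$ be a determinantal pair on $A=M_n(F)$, and let $s\ge b$. Put
\[
 \mathfrak{y}=\{Y\in A\otimes L_1\mid\omega(Y)>s-b\}.
\]
For $X\in\fh_s$ and $Y\in\mathfrak{y}$, we define
\[
 \Phi(X,Y)=(1+Y)^{-1}(1+aX)\,\tau(1+Y),\qquad
 Q(X)=\prod_{i=0}^{\ell-1}\bigl(1+\tau^i(a)X\bigr)\in F[X].
\]
In this section, all compact groups carry their Haar measure of total mass one. On $H_s=1+\fh_s$ it is the additive Haar measure.

\begin{lem}\label{lem:bij}
The maps $\Phi\colon\fh_s\times\mathfrak{y}\to H_{L,s-w}$ and $Q\colon\fh_s\to H_s$ are measure preserving bijections.
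\end{lem}
\begin{proof}
We use the following observation. Let $R$ be a map on a lattice $\{\omega>r\}$ with $R(0)=0$ and
\begin{equation}\label{contr}
 \omega\bigl(R(Z)-R(Z')\bigr)>\omega(Z-Z')\qquad\text{for }Z\ne Z'.
\end{equation}
Then $Z\mapsto Z+R(Z)$ is an isometry of the lattice into itself. It permutes the finitely many cosets of each smaller ball, so it is a measure preserving bijection.

By Lemma \ref{lem:a}, applied to the coordinates in an orthogonal basis of $A$, the linear map $(X,Y)\mapsto Z=aX+(\tau-1)Y$ satisfies
\begin{equation}\label{splitA}
 \omega(Z)=\min\bigl(\omega(aX),\ \omega(Y)+c\bigr).
\end{equation}
It identifies $\fh_s\times\mathfrak{y}$ with $\fh_{L,s-w}$. In the coordinate $Z$, we have
\[
 \Phi=1+Z+R(Z),\qquad R(Z)=(1+Y)^{-1}\bigl(aX\,\tau(Y)-YZ\bigr).
\]
Expand $(1+Y)^{-1}$ as a geometric series. Each monomial of $R$ has one factor $aX$ or $Z$, whose norm exceeds $s-w\ge c$. Its other factors are $Y$ or $\tau(Y)$. They have positive norm, and there is at least one of them.

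Now change $Z$ by $D\neq0$. By \eqref{splitA}, the first kind of factor changes by an element of norm at least $\omega(D)$. The second kind changes by an element of norm at least $\omega(D)-c$. In both cases, the other factors bring the norm of the change above $\omega(D)$. This proves \eqref{contr} for $\Phi$.

Next, $Q(X)=1+X+\sum_{k=2}^\ell a_kX^k$, where $a_k$ is the $k$-th elementary symmetric function of the conjugates of $a$. For \eqref{contr}, it suffices to show that $v(a_k)+(k-1)s\ge0$. If $k<\ell$, then $a_k$ is a sum of traces of products of $k$ conjugates of $a$, because $\ell$ is prime. So $v(a_k)\ge-(k-1)w$ by Lemma \ref{lem:a}. For $k=\ell$, we have $v(a_\ell)=-\ell w=-(\ell-1)b$. Since $w\le b\le s$, the claim follows.
\end{proof}

For $h\in\GL_n(L)$, put $\mathcal{N}h=h\,\tau(h)\cdots\tau^{\ell-1}(h)$.

\begin{lem}\label{lem:match}
Let $h=\Phi(X,Y)$. Then $\mathcal{N}h$ is conjugate to $Q(X)$, and $\theta_L(h)=\theta(Q(X))$.
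\end{lem}
\begin{proof}
We have $\mathcal{N}h=(1+Y)^{-1}Q(X)(1+Y)$. The elements $1+Y$ and $1+aX$ lie in $H_{L,0}$, on which $\theta_L$ is a $\tau$-invariant character. Hence $\theta_L(h)=\theta_L(1+aX)$. This equals $\theta(Q(X))$ by Lemma \ref{lem:lift}.3, applied to the subalgebra generated by $X$.
\end{proof}

\subsection{Trace identity}
Assume in this subsection that $F$ has characteristic zero. Let $\pi$ be an irreducible tempered representation of $\GL_n(F)$, with character $\Theta_\pi$. Then $\pi_L$ is the lift of Arthur and Clozel (\cite[Lemma VII.2.6]{HT}). By \cite[Chapter 1, \S2 and Theorem 6.2]{AC}, there is an isomorphism $I_\tau$ between $\pi_L$ and its $\tau$-conjugate such that
\begin{equation}\label{shin}
 \tr\bigl(\pi_L(f)I_\tau\bigr)=\int f(h)\,\Theta_\pi(\mathcal{N}h)\,dh
 \qquad\text{for } f\in C_c^\infty(\GL_n(L)).
\end{equation}
Here $\Theta_\pi(\mathcal{N}h)$ is the value at an element of $\GL_n(F)$ conjugate to $\mathcal{N}h$, and it is locally integrable in $h$.

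\begin{prop}\label{prop:FL}
Let $s\ge b$. Let $f$ be the idempotent attached to the character $\theta_L$ of $H_{L,s-w}$. Then $\tr(\pi_L(f)I_\tau)$ is the multiplicity of $\theta|_{H_s}$ in $\pi$.
\end{prop}
\begin{proof}
By \eqref{shin} and Lemmas \ref{lem:bij} and \ref{lem:match}, the trace equals
\begin{align*}
 \int_{H_{L,s-w}}\theta_L(h)^{-1}\Theta_\pi(\mathcal{N}h)\,dh
 &=\int_{\fh_s}\theta(Q(X))^{-1}\Theta_\pi(Q(X))\,dX\\
 &=\int_{H_s}\theta(k)^{-1}\Theta_\pi(k)\,dk.\qedhere
\end{align*}
\end{proof}

\begin{rem}\label{rem:sharp1}
The identity fails for $w\le s<b$, already for $n=1$ and trivial $\theta$. Indeed, let $\pi$ be a non-trivial character of $F^\times/\Nr_{L/F}(L^\times)$. Then the trace is $1$ and the multiplicity is $0$.
\end{rem}

\section{Galois extensions}\label{sec:gal}
We reduce to characteristic zero by the method of close fields. The normalization of $v$ plays no role in Sections \ref{sec:det} and \ref{sec:cyc}. So we may give the field $F'$ below the valuation with the same value group as that of $F$.

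\begin{lem}\label{lem:close}
Suppose that $F$ has characteristic $p$. Fix a determinantal pair $(\omega,\theta)$ on $M_n(F)$, a finite Galois extension $L/F$, an irreducible representation $\pi$ of $\GL_n(F)$ and numbers $s,t\ge0$. There are data of the same kind over a field $F'$ of characteristic zero for which the following are unchanged:
\begin{itemize}
\item the numbers $\lambda(\omega)$, $b(L/F)$, $w(L/F)$ and $\sw(\sigma_\pi\otimes\sigma_\pi^\vee)$,
\item whether $\pi$ is tempered,
\item the multiplicities of $\theta|_{H_s}$ in $\pi$ and of $\theta_L|_{H_{L,t}}$ in $\pi_L$.
\end{itemize}
\end{lem}
\begin{proof}
For a large integer $l$, choose $F'$ with $\cO_F/\fp_F^l\simeq\cO_{F'}/\fp_{F'}^l$. By \cite{De}, the Weil groups of $F$ and $F'$ agree modulo their $l$-th ramification subgroups, together with their filtrations. Thus $L$ corresponds to an extension $L'/F'$ with $\cO_L/\fp_F^l\cO_L\simeq\cO_{L'}/\fp_{F'}^l\cO_{L'}$, compatibly with the Weil groups. The parameter of $\pi$ corresponds to that of a representation $\pi'$. This preserves $b$, $w$, the Swan conductor and temperedness.

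Fix an integer $r$. For $l$ large, the correspondence is compatible with Kazhdan's isomorphism \cite{Ka} at level $r$, by \cite[\S6]{ABPS} or \cite[\S7]{Ga}. In particular, the vectors of $\pi$ and of $\pi'$ fixed by the congruence subgroups of level $r$ give the same representation of $\GL_n(\cO_F/\fp_F^r)$. The same holds for $\pi_L$ and $\pi'_{L'}$.

It remains to move $(\omega,\theta)$. Take an $\omega$-orthogonal basis of integral matrices which contains $1$. Replace it by a congruent basis over $F'$ which contains $1$, and define $\omega'$ by declaring the new basis orthogonal with the same norms. For $l$ large, the structure constants of the two bases agree to any prescribed precision. Hence $\omega'$ satisfies the product inequality and $\lambda(\omega')=\lambda(\omega)$. Moreover $H_0/H_u\simeq H'_0/H'_u$, for a fixed $u$ such that $\theta$ is trivial on $H_u$. Let $\theta'$ correspond to $\theta$.

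In \eqref{rel} we may rescale so that $0\le\omega(X)<1$, and then $\omega(Y)>-1$. The relation depends only on $X$ and $Y$ modulo $\fh_{u+1}$. So it holds for $\theta'$ when $l$ is large. The pivots which define $\theta_L$ are needed only modulo $H_u$, so $\theta_L$ corresponds to $\theta'_{L'}$.

Finally, conjugate $H_0$ into $\GL_n(\cO_F)$ and $H_{L,0}$ into $\GL_n(\cO_L)$, and approximate the two conjugating matrices over $F'$ and $L'$. For $r$ large, depending only on the data over $F$, both multiplicities are then read off from the representations of finite groups compared above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BC}]
After an unramified twist, $\pi$ is tempered. By Lemma \ref{lem:close}, we may assume that $F$ has characteristic zero. We use induction on $[L:F]$. If $L\ne F$, then $L$ contains a cyclic extension $F_1/F$ of prime degree, since $\Gal(L/F)$ is solvable. We have $b(F_1/F)\le s$. Put $s_1=s-w(F_1/F)$. By Proposition \ref{prop:FL}, the tempered representation $\pi_{F_1}$ contains the character $\theta_{F_1}$ of $H_{F_1,s_1}$.

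By \eqref{herb}, we have $b(L/F_1)\le b(L/F)-w(F_1/F)\le s_1$. So the induction hypothesis applies to $L/F_1$ and the pair $(\omega,\theta_{F_1})$. We conclude by Lemma \ref{lem:lift}.2 and the additivity of $w$.
\end{proof}

\section{Adjoint Swan conductor}\label{sec:ad}
Normalize the Haar measure by $\vol\GL_n(\cO_F)=1$, and let $\mu$ be the Plancherel measure.

\begin{lem}\label{lem:Pl}
There is a constant $c_n>0$, depending only on $n$, with the following property. If $F$ has characteristic zero and $\mathcal{C}$ is the connected component of $\pi$ in the tempered dual of $\GL_n(F)$, then
\[
 \mu(\mathcal{C})\ge c_n\,q_F^{\,e_F\sw(\sigma_\pi\otimes\sigma_\pi^\vee)/2}.
\]
\end{lem}
\begin{proof}
The component is a quotient, of degree bounded in terms of $n$, of the compact torus of unitary unramified characters of a Levi subgroup. We use the explicit Plancherel formula (\cite{Sh}, \cite{AP}, \cite[\S3]{HII}). Up to a factor bounded below in terms of $n$, the density on this torus is the absolute value of the adjoint gamma factor at $0$, with the factors that vanish identically removed.

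This absolute value is $q_F^{f/2}$, where $f$ is the adjoint Artin conductor, times at most $n^2$ quotients
\[
 |1-zq_F^{-i}|\big/|1-z^{-1}q_F^{-i-1}|,\qquad i\in\tfrac12\mathbb{Z}_{\ge0}.
\]
Here $z$ is a character of the torus times a constant of absolute value one. The denominators are at most $2$. A numerator with $i>0$ is at least $1-2^{-1/2}$. If $i=0$ and $z$ is constant, then $z$ is a non-trivial root of unity of order at most $n$. If $z$ is not constant, then $\log|1-z|$ has mean zero. The lemma follows from Jensen's inequality, since $f$ is at least the Swan conductor.
\end{proof}

\begin{prop}\label{prop:ad}
Let $(\omega,\theta)$ be a determinantal pair on $M_n(F)$, and let $s\ge0$. If an irreducible representation $\pi$ contains $\theta|_{H_s}$, then
\[
 \sw(\sigma_\pi\otimes\sigma_\pi^\vee)\le2\lambda(\omega)+2n^2s.
\]
\end{prop}
\begin{proof}
By Lemmas \ref{lem:close} and \ref{lem:par}.2, we may assume that $F$ has characteristic zero and that $\pi$ is tempered. Write $S$ for the left hand side. Let $T/F$ be a tame Galois extension. By Theorem \ref{thm:BC}, $\pi_T$ contains the character $\theta_T$ of $H_{T,s}$. So does every member of its component $\mathcal{C}$. The Plancherel formula for the idempotent of this character, with Lemma \ref{lem:Pl}, gives
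\[
 \vol(H_{T,s})^{-1}\ge\mu(\mathcal{C})\ge c_n\,q_T^{\,e_TS/2}.
\]

The volume of $H_{T,s}$ is at least the additive volume of $\fh_{T,s}$, normalized by $M_n(\cO_T)$. Take an orthogonal basis $(X_i)$ with exterior product $\Delta$. Then $\fh_{T,s}$ consists of the sums $\sum x_iX_i$ with $v(x_i)>s-\omega(X_i)$. Hence
\[
 \vol(H_{T,s})^{-1}\le q_T^{\,e_T(\lambda(\omega)+n^2s)+n^2}.
\]
We compare the exponents, divide by $e_T$, and let $e_T$ tend to infinity.
\end{proof}

\section{Characterization}\label{sec:conv}
\begin{proof}[Proof of Theorem \ref{thm:conv}]
Put $d=[L:K]$ and $k=(n^2+1)d$. Consider $n^2d$ copies of $\pi_L$ together with the $d$ Galois conjugates of $\pi'$. These $k$ representations all contain $\theta_L|_{H_{L,t}}$, by Theorem \ref{thm:BC} and Lemma \ref{lem:lift}.1.

Apply Lemma \ref{lem:det} to $(\omega,\theta_L)$ and the standard norm on $L^k$. We obtain a determinantal pair on $M_{kn}(L)$, whose invariant $\lambda$ is $k^2\lambda(\omega)$. By Lemmas \ref{lem:det}.2 and \ref{lem:par}.1, its character at level $t$ occurs in an irreducible subquotient of the parabolic induction of the $k$ representations. That subquotient has the parameter
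\[
 \Sigma=\bigl(\sigma^{\oplus n^2d}\oplus\Ind_{L/K}\sigma_{\pi'}\bigr)\big|_{W_L}.
\]
By Propositions \ref{prop:ad} and \ref{prop:BHK},
\begin{equation}\label{ineq1}
 k^{-2}\sw(\Sigma\otimes\Sigma^\vee)\le\sw(\sigma\otimes\sigma^\vee)+2n^2t.
\end{equation}

Let $\|\cdot\|_x$ be the $L^2$-norm on class functions on $I_K^x$, and identify representations with their characters. By \eqref{herb} and the definition of $\sw$,
\begin{align*}
 k^{-2}\sw(\Sigma\otimes\Sigma^\vee)&\ge\int_b^\infty\bigl(n^2-\|k^{-1}\Sigma\|_x^2\bigr)\,dx,\\
 \sw(\sigma\otimes\sigma^\vee)&\le n^2b+\int_b^\infty\bigl(n^2-\|\sigma\|_x^2\bigr)\,dx.
\end{align*}
So \eqref{ineq1} gives
\begin{equation}\label{ineq2}
 \int_b^\infty\bigl(\|\sigma\|_x^2-\|k^{-1}\Sigma\|_x^2\bigr)\,dx\le n^2(b+2t).
\end{equation}

For $x>b$, let $n\,u(x)$ be the total dimension of the constituents of $\sigma_{\pi'}|_{I_K^x}$ which do not occur in $\sigma$. The function $u$ is non-increasing, and its values lie in $\{0,1/n,\dots,1\}$. Since $\sigma$ is irreducible, its constituents on the normal subgroup $I_K^x$ form one $W_K$-orbit and have equal multiplicities. The character of $\Ind_{L/K}\sigma_{\pi'}$ is $W_K$-invariant. Therefore, on $I_K^x$,
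\[
 d^{-1}\Ind_{L/K}\sigma_{\pi'}=(1-u)\sigma+\rho.
\]
Here $u=u(x)$, and $\rho$ is a non-negative combination of irreducible characters orthogonal to $\sigma$, with $\rho(1)=nu$. In particular $\|\rho\|_x\le nu$.

Put $\epsilon=1/(n^2+1)$. Then $k^{-1}\Sigma=(1-\epsilon u)\sigma+\epsilon\rho$. Since $\|\sigma\|_x\ge1$, the integrand in \eqref{ineq2} is
\[
 (2\epsilon u-\epsilon^2u^2)\|\sigma\|_x^2-\epsilon^2\|\rho\|_x^2
 \ \ge\ 2\epsilon u-\epsilon^2u^2(1+n^2)\ \ge\ \epsilon u.
\]
If $u(x)>0$, then \eqref{ineq2} yields $(x-b)\epsilon/n\le n^2(b+2t)$. This proves the theorem.
\end{proof}

\section{Induction}\label{sec:AI}
Let $F$ be as in Theorem \ref{thm:AI}. Let $L$ be its Galois closure over $K$. Put $b=b(F/K)=b(L/K)$ and $w_0=w(F/K)$, so that $w_0\le b$. By Proposition \ref{prop:simple}, the pair $(\omega,\theta)$ restricts to a determinantal pair $(\omega,\theta')$ on the $F$-algebra $A'=\End_F(V)$.

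Let $L_1,\dots,L_d$ be the field $L$, made into an extension of $F$ by the $d=[F:K]$ embeddings. We have $F\otimes_KL=\prod_iL_i$, with primitive idempotents $\varepsilon_i$. The centralizer of this algebra in $A_L$ is
\[
 A'\otimes_KL=\bigoplus_i\varepsilon_iA_L\varepsilon_i=\prod_iA'\otimes_FL_i.
\]
Let $P$ be the block upper triangular subgroup of $\GL_n(L)$ for these idempotents.

\begin{lem}\label{lem:Levi}
Let $h\in H_{L,4b}\cap P$, with diagonal blocks $h_i\in A'\otimes_FL_i$. Then $\omega(h_i-1)>2b$ and $\theta_L(h)=\prod_i\theta'_{L_i}(h_i)$.
\end{lem}
\begin{proof}
By the formula for the trace of a fractional ideal, the minimum of $v(\Tr_{F/K}z)-v(z)$ over $z\in F^\times$ is $w_0$. So the trace form identifies $(F,v+w_0)$ with the dual of $(F,v)$. An orthogonal basis $(m_j)$ of $F$ over $K$ and its dual basis $(m_j^*)$ thus satisfy $v(m_j)+v(m_j^*)=-w_0$. The idempotent $\varepsilon_i$ is $\sum_jm_j\otimes m_j^*$, with $m_j^*$ embedded in $L_i$. Hence
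\begin{equation}\label{idem}
 \omega(\varepsilon_i)\ge-w_0\ge-b.
\end{equation}
It follows that the Levi component $h^0=1+\sum_i\varepsilon_i(h-1)\varepsilon_i$ and the unipotent element $(h^0)^{-1}h=1+Z$ both lie in $H_{L,2b}$.

We have $\varepsilon_iZ\varepsilon_j=0$ for $i\ge j$, so $1+Z=(1+Z\varepsilon_d)\cdots(1+Z\varepsilon_1)$. By \eqref{idem}, we have $\omega(Z\varepsilon_i)+\omega(\varepsilon_i)>0$. The relation \eqref{rel} for $\theta_L$ gives
\[
 \theta_L(1+Z\varepsilon_i)=\theta_L(1+\varepsilon_iZ\varepsilon_i)=1.
\]
Hence $\theta_L(h)=\theta_L(h^0)$.

Let $M$ be the $F$-space $F\otimes_KL$ with the tensor product norm. Let $M'$ be the same space, normed as the orthogonal sum of the $L_i$. The identity $M\to M'$ has norm at least $0$. This gives $\omega(h_i-1)\ge\omega(h^0-1)>2b$. By \eqref{idem}, the identity $M'\to M$ has norm at least $-b$.

An orthogonal basis of $L$ over $K$ is also an orthogonal basis of $M$ over $F$. So $\theta_L(h^0)=\theta'_M(h^0)$. We apply \eqref{relM} with $Y$ the identity $M\to M'$ and with $X=h^0-1$, viewed as a map from $M'$ to $M$. It gives $\theta'_M(h^0)=\theta'_{M'}(h^0)$. The latter is $\prod_i\theta'_{L_i}(h_i)$ by Lemma \ref{lem:det}.2.
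\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AI}]
By Lemma \ref{lem:par}.2, we may assume that $\pi'$ is tempered. We have $b(L_i/F)\le b$ by \eqref{herb}. By Theorem \ref{thm:BC}, the base change $\pi'_{L_i}$ therefore contains the restriction of $\theta'_{L_i}$ to level $2b$. By Lemmas \ref{lem:Levi} and \ref{lem:par}.1, some irreducible subquotient of $\pi'_{L_1}\times\dots\times\pi'_{L_d}$ contains $\theta_L|_{H_{L,4b}}$. Its parameter is the restriction of $\Ind_{F/K}\sigma_{\pi'}$ to $W_L$.

We apply Theorem \ref{thm:conv} with $t=4b$, noting that $1+9n^3(n^2+1)\le19n^5$. For $x>19n^5b$, every constituent of $\Ind_{F/K}\sigma_{\pi'}$ on $I_K^x$ occurs in $\sigma$. These constituents lie in a single $W_K$-orbit, and both representations of $W_K$ have dimension $n$. Hence their restrictions to $I_K^x$ are isomorphic.
\end{proof}

A simple character factors through the determinant on $H_0\cap\Aut_E(V)$ (\cite[\S3.2]{BK}). So it equals $\xi\circ\det_E$ there, for some character $\xi$ of $E^\times$.

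\begin{cor}\label{cor:LLC}
If $E/K$ is separable and $x>19n^5\,b(E/K)$, then
\[
 \sigma|_{I_K^x}\simeq(\Ind_{E/K}\xi)^{\oplus n/[E:K]}\big|_{I_K^x}.
\]
\end{cor}
\begin{proof}
Take $F=E$ and $\pi'=\xi\circ\det_E$ in Theorem \ref{thm:AI}.
\end{proof}

\begin{rem}\label{rem:sharp2}
The representations of Swan conductor one show that an error of the order of $b(E/K)$ does occur. Let $n>1$ be a power of $p$, and let $\varpi$ be a uniformizer of $K$. Take $\beta$ to be the inverse of a root of $X^n+\varpi X+\varpi$. Then $b(E/K)=1/(n-1)$. The character $\xi$ is tame, because $\Tr_{E/K}(\cO_E)\subset\fp_K$. So $\Ind_{E/K}\xi$ contains the trivial character of wild inertia. On the other hand, $\sigma$ has slope $1/n$. Hence the isomorphism in Corollary \ref{cor:LLC} fails for $x<(1-1/n)\,b(E/K)$.
\end{rem}

\end{document}
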